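\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.25cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\G}{\mathcal G}
\newcommand{\Proj}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\sing}{\mathrm{sing}}

\title{A converse to Andreotti's theorem on the Gauss map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(A,\Theta)$ be an indecomposable complex principally polarized abelian variety of dimension $g\ge4$. Andreotti deduced Torelli's theorem from the fact that, for a Jacobian, the branch locus of the Gauss map of $\Theta$ is projectively dual to the canonical curve.

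We prove the converse: if the dual of the branch locus is an irreducible curve, then $(A,\Theta)$ is a Jacobian. This answers a question of Smith and Varley, and makes Andreotti's construction a solution of the Schottky problem. For $g\ge5$ it suffices that the divisors $\theta=\partial_v\theta=0$ be non-normal for $v$ in a nondegenerate curve.

We also treat divisors in arbitrary polarizations. When the dual of the branch locus is a smooth curve of genus at least two cut out by quadrics, and the ambient variety is the Albanese variety of the divisor, only Jacobians and Prym varieties of double covers occur, up to isogeny.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History, motivation and goal}

All varieties in this paper are complex, and ppav stands for principally polarized abelian variety. Andreotti \cite{And} recovered a smooth curve from its polarized Jacobian by showing that the branch locus of the Gauss map of the theta divisor is dual to the canonical curve. Abreu, Pacini and Pagani \cite{APP} recently filled two gaps in the classical accounts of this computation and extended it to nodal curves.

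The construction makes sense for every indecomposable ppav, and one expects it to return a hypersurface. Smith and Varley \cite{SV} singled out two properties of the theta divisor of a nonhyperelliptic Jacobian:
\begin{enumerate}
\item the branch locus of the Gauss map is dual to a nondegenerate curve;
\item the Gauss divisors parametrized by that curve are reducible.
\end{enumerate}
They asked whether these properties characterize Jacobians. They noted that each forces a curve of non-normal Gauss divisors, and they examined the question for the Prym-canonical curve of a Prym variety. Earlier, Beauville and Debarre \cite{BD} had related special Gauss divisors to the singular locus of $\Theta$.

Grushevsky and Shatsila \cite{GS} settled the question for property (2), using Schreieder's theorem on curve summands of theta divisors \cite{Sch}. Their result does not apply to property (1), which only yields Gauss divisors that are singular in codimension one. Such a divisor could be irreducible, since its two local branches could be exchanged along the singular locus. Our goal is to settle the question for property (1), the one on which Andreotti's proof rests.

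\subsection{Overview of the results}

Let $A$ be an abelian variety of dimension $g$. Set $V:=T_0A$, let $\Proj$ be the space of lines in $V$, and let $\Proj^\vee$ be its dual. An ample prime divisor $X\subset A$ has a generically finite Gauss map
\[
\G\colon X^{\sm}\to\Proj^\vee,\qquad x\mapsto T_xX .
\]
As in \cite{And,APP}, we let $\Br(X)\subset\Proj^\vee$ be the branch locus of the projection from the normalized closure of the graph of $\G$. It is a divisor. We write $\Br(X)^\vee\subset\Proj$ for the union of the duals of its irreducible components.

\begin{thma}[Theorem~\ref{thm:main}]
An indecomposable ppav $(A,\Theta)$ of dimension $g\ge4$ is the Jacobian of a smooth curve if and only if $\Br(\Theta)^\vee$ is an irreducible curve.
\end{thma}

No assumption is made on the degree, genus or singularities of the curve, or on the endomorphisms of $A$. Hyperelliptic Jacobians are included, because the hyperplanes in their branch locus are dual to points of the canonical image. The condition has no content for $g=3$, where every indecomposable ppav is a Jacobian.

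Let $\theta$ be a theta function defining $\Theta$. For $[v]\in\Proj$, the \emph{Gauss divisor} $\Gamma_v\subset\Theta$ is defined by $\theta=\partial_v\theta=0$. The main step towards Theorem~A is the following criterion, which for $g\ge 5$ covers both properties of Smith and Varley.

\begin{thmb}[Theorem~\ref{thm:nonnormal}]
An indecomposable ppav of dimension $g\ge5$ is a Jacobian if and only if there is an irreducible nondegenerate curve $F\subset\Proj$ such that $\Gamma_v$ is non-normal for general $[v]\in F$.
\end{thmb}

In particular, it is enough that one component of the ramification divisor of $\G$ on $\Theta^{\sm}$ dominate the dual of a nondegenerate curve.

The proofs proceed in four steps. In the first, we show that a nonhyperelliptic theta divisor has only ordinary double points in codimension four in $A$ (Proposition~\ref{prop:sing}). We build on the work of Meng--Popa \cite{MeP} and Huang--Jiang \cite{HJ} on the first Hodge ideal.

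In the second step, we study a component $T$ of the singular locus of $\Gamma_v$. The quasi-periodicity of $\theta$ forces every subvariety of $T$ to meet $\Theta^{\sing}$ in codimension at most one, and near the intersection the Hessian of $\theta$ bounds the Hessian of $\Gamma_v$ from below (Lemma~\ref{lem:pole}).

In the third step, we let $v=v(t)$ move along $F$ and prove that $\partial_v^3\theta/\partial_{v''}\theta$ is a nonzero constant on $T$ (Proposition~\ref{prop:constant}). The two square roots of its negative label the two branches of $\Gamma_v$ along $T$. The Lefschetz theorem then shows that $\Gamma_v$ is reducible, and \cite{GS} gives Theorem~B.

The fourth step deals with ramification that is invisible on $\Theta$. A priori, the Gauss graph could ramify only along exceptional divisors. Lemma~\ref{lem:contracted} excludes this under the hypothesis of Theorem~A.

Our last result describes what happens in other polarizations. Its proof is independent of the preceding ones.

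\begin{thmc}[Theorem~\ref{thm:prym}]
Let $X\subset A$ be an ample prime divisor with Albanese variety $A$, where $g\ge4$. Assume that $F=\Br(X)^\vee$ is a smooth irreducible curve of genus at least two, cut out scheme-theoretically by quadrics. Then an isogeny maps $X$ onto a translate of one of the following:
\begin{enumerate}
\item[(i)] the theta divisor of $J(F)$;
\item[(ii)] a component of $\{\OO_C(D): D\ge0,\ \Nm D\in|\omega_F\otimes\eta|\}$ in the Prym variety of a connected double cover $\pi\colon C\to F$, where $\pi_*\OO_C=\OO_F\oplus\eta^{-1}$.
\end{enumerate}
\end{thmc}

We leave open Theorem~B for $g=4$ and for degenerate curves, as well as the analogue of Theorem~A for the stable semi-abelic pairs considered in \cite{APP}.

\section{Preliminaries}

\subsection{Gauss maps and branch loci}\label{sub:gauss}

Let $X\subset A$ be an ample prime divisor, and let $Y\to\Proj^\vee$ be the normalization of $\Proj^\vee$ in the function field of $X$. This is the finite part of the Stein factorization of the normalized Gauss graph. By purity it is \'etale outside $\Br(X)$; see \cite[Section~2.2]{APP}.

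We regard $\omega\in V^\vee$ as an invariant $1$-form on $A$. It vanishes on each irreducible subvariety $\Phi$ of $\G^{-1}([\omega])$. Hence it vanishes on the abelian subvariety $B$ generated by $\Phi-\Phi$, which we call the subvariety \emph{generated} by $\Phi$. We let $\Pi_B\subset\Proj^\vee$ be the linear space of forms vanishing on $B$. We will often use that $A$ has countably many abelian subvarieties.

\begin{lemma}\label{lem:span}
The variety $\Br(X)^\vee$ spans $\Proj$.
\end{lemma}

\begin{proof}
Suppose it lies in a hyperplane $\omega_0$. By biduality, every component of $\Br(X)$ is a cone with vertex $\omega_0$. A general line through $\omega_0$ then meets $\Br(X)$ at most in $\omega_0$, so its preimage in $Y$ is a union of rational curves. Thus $X$ is covered by rational curves, which is impossible in $A$.
\end{proof}

\subsection{Projective duality}

Let $F\subset\Proj$ be an irreducible nondegenerate curve, with local parametrization $v(t)\in V$. Set
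\[
\Lambda_k(t):=\{[\omega]\in\Proj^\vee:\ \omega(v(t))=\dots=\omega(v^{(k-1)}(t))=0\}.
\]
The hypersurface $F^\vee$ is swept out by the spaces $\Lambda_2(t)$. Its tangent hyperplane at a general point of $\Lambda_2(t)$ is $\Lambda_1(t)$.

\begin{lemma}\label{lem:transversal}
For very general $t$, we have $\dim\G^{-1}(\Lambda_k(t))\le g-1-k$.
\end{lemma}

\begin{proof}
Let $Z$ be a component, and let $m$ be the dimension of a general fiber of $\G|_Z$. Every point of $\G(Z)$ lies in some $\Pi_B$ with $\dim B\ge m$, so $\G(Z)\subset\Pi_B$ for a single such $B$. Since $F$ is nondegenerate, the Wronskian shows that $\Lambda_k(t)\cap\Pi_B$ is empty or has dimension $g-1-\dim B-k$, for very general $t$ and all $B$. The bound follows.
\end{proof}

\subsection{Theta divisors}

We collect the results on theta divisors that we use. We always take $\Theta$ symmetric. For $w\in\Theta^{\sing}$, let $Q_w$ be the Hessian of $\theta$ at $w$. It is a symmetric bilinear form on $V$, defined up to a scalar.

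\begin{theorem}\label{thm:known}
Let $(A,\Theta)$ be an indecomposable ppav of dimension $g\ge4$.
\begin{enumerate}
\item[(i)] The divisor $\Theta$ is normal \cite{EL}. If $\dim\Theta^{\sing}=g-3$, then $(A,\Theta)$ is a hyperelliptic Jacobian \cite{MeP,HJ}.
\item[(ii)] Let $Z$ be the zero scheme of the Hodge ideal $I_1(\Theta)$. It contains every subvariety of codimension $5$ in $A$ along which $\Theta$ has multiplicity at least $3$ \cite[Theorem~E]{MuP}. If $\dim Z\ge1$, then $Z$ is integral, it generates $A$, and $\Theta=Z+Z'$ for an irreducible subvariety $Z'$ of dimension $g-1-\dim Z$ \cite[Sections~3 and~4]{MeP}.
\item[(iii)] If $g=5$ and $\Theta$ has a point of multiplicity at least $3$, then $(A,\Theta)$ is a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold \cite{CM}. In the second case $\Theta^{\sing}$ is a point \cite{Bea82}.
\item[(iv)] If $g=4$, $\Theta$ is singular and $(A,\Theta)$ is not a Jacobian, then $\Theta$ has an ordinary double point at a $2$-torsion point \cite{Bea77,GSM}.
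\item[(v)] If $\Gamma_v$ is reducible for general $[v]$ in an irreducible nondegenerate curve, then $(A,\Theta)$ is a Jacobian \cite[Proposition~11]{GS}.
\end{enumerate}
\end{theorem}

Both proofs of the second assertion in (i) use a theorem of Chen \cite{Chen}.

\section{Singularities of theta divisors in low codimension}

In this section we determine the rank of $Q_w$ along the largest strata of $\Theta^{\sing}$. The scheme $Z$ of Theorem~\ref{thm:known}(ii) is a symmetric summand of $\Theta$, so we begin with such summands.

\begin{lemma}\label{lem:symmetric}
Assume that $\Theta=Z+Z'$, where $Z$ and $Z'$ are irreducible of positive dimensions adding up to $g-1$. If $Z=-Z$ and $Z$ generates $A$, then $\dim\Theta^{\sing}\ge g-3$.
\end{lemma}

\begin{proof}
Choose resolutions $\widetilde Z$ and $\widetilde Z'$ such that $-1$ lifts to $\widetilde Z$. Consider on $\widetilde Z\times\widetilde Z'$ the maps $f(z,y)=z+y$ and $\iota(z,y)=(-z,y)$. The image of $df$ is $T_zZ+T_yZ'$ for general $z$ and $y$, and this is unchanged by $\iota$. Hence $\G\circ f\circ\iota=\G\circ f$.

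Let $J$ be the fixed divisor of the linear system spanned by the $f^*\partial_u\theta$, for $u\in V$. The rational map $\G\circ f$ is given by the moving part, so the class $f^*\Theta-J$ is $\iota$-invariant. Therefore
\[
(J-\iota J)|_{\widetilde Z\times\{y\}}\sim(t_y^*\Theta-t_{-y}^*\Theta)|_{\widetilde Z}.
\]
The right-hand side varies with $y$, since $Z$ generates $A$. It follows that some component $D$ of $J$ dominates both factors. By construction $f(D)\subset\Theta^{\sing}$.

Suppose that $\dim f(D)\le g-4$. Then $df$ has rank at most $g-3$ along $D$, and hence along $\iota D$. So both divisors have intersection number zero with $f^*\Theta^{g-2}$. The K\"unneth components of $(f\iota)^*\Theta^{g-2}$ and $f^*\Theta^{g-2}$ of degree $i$ on $\widetilde Z$ differ by the sign $(-1)^i$. Thus the $H^1\otimes H^1$ component of $[D]$ cancels when we add the two numbers, and
\[
0=(D+\iota D)\cdot f^*\Theta^{g-2}
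=2\,(D_y\times\widetilde Z'+\widetilde Z\times D_z)\cdot f^*\Theta^{g-2},
\]
where $D_y$ and $D_z$ are general fibers of $D$. The divisors $D_y\times\widetilde Z'$ cover $\widetilde Z\times\widetilde Z'$, and $f$ is generically finite. Hence the last number is positive, a contradiction.
\end{proof}

\begin{proposition}\label{prop:sing}
Let $(A,\Theta)$ be a ppav with $g\ge5$ and $\dim\Theta^{\sing}=g-4$. Then the locus
\[
\Sigma:=\{w\in\Theta^{\sing}:\rk Q_w\le3\}
\]
has dimension at most $g-5$, and $Q_w\neq0$ at the general point of each component of $\Sigma$ of dimension $g-5$.
\end{proposition}

\begin{proof}
The zero scheme $Z$ of $I_1(\Theta)$ is symmetric and is supported in $\Theta^{\sing}$. By Theorem~\ref{thm:known}(ii) and Lemma~\ref{lem:symmetric}, it is finite.

Cut $A$ with $g-4$ general very ample divisors. We obtain a threefold with isolated singularities in a smooth fourfold, and its first Hodge ideal is trivial by \cite[Section~16]{MuP}. Hence the minimal exponent of each singularity is at least $2$ \cite{Sai}. The spectrum of an isolated hypersurface singularity in four variables is symmetric about $2$, and its smallest member is the minimal exponent and has multiplicity one. So every Milnor number equals one. This proves $\dim\Sigma\le g-5$.

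The last assertion follows from Theorem~\ref{thm:known}(ii) if $g\ge6$, and from Theorem~\ref{thm:known}(iii) if $g=5$.
\end{proof}

\section{Non-normal Gauss divisors}

This section proves Theorem~B. Throughout, $(A,\Theta)$ is an indecomposable ppav of dimension $g\ge4$. We let $H$ be the Hermitian form of the polarization, linear in the first variable, and we normalize $\theta$ so that $\theta(z+\lambda)/\theta(z)$ is a constant multiple of $e^{\pi H(z,\lambda)}$ for each period $\lambda$.

\subsection{The singular locus of a Gauss divisor}

Let $T\subset\Theta$ be an irreducible subvariety of positive dimension, not contained in $\Theta^{\sing}$, along which $\Gamma_v$ is singular. On the preimage of $T$ in $V$ we have
\begin{equation}\label{eq:c}
\theta=\partial_v\theta=0,\qquad \partial_u\partial_v\theta=c\,\partial_u\theta\quad\text{for all }u\in V,
\end{equation}
where $c$ is a meromorphic function, holomorphic away from $\Theta^{\sing}$. In particular $\partial_v^2\theta=0$ on $T$. At $x\in T\cap\Theta^{\sm}$, the Hessian of $\partial_v\theta|_\Theta$ is the form
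\begin{equation}\label{eq:q}
q(u,u')=\partial_u\partial_{u'}\partial_v\theta-c\,\partial_u\partial_{u'}\theta,\qquad u,u'\in T_x\Theta .
\end{equation}

We call $v$ \emph{generic} if it is tangent to no proper abelian subvariety. A very general point of a nondegenerate curve is generic. The first part of the next lemma is in the spirit of \cite{BD}.

\begin{lemma}\label{lem:pole}
With the above notation, the following properties hold.
\begin{enumerate}
\item[(i)] If $c$ is holomorphic on the normalization of $T$, then $H(v,T_0B)=0$, where $B$ is generated by $T$.
\item[(ii)] If $v$ is generic, there is a subvariety $P\subset T\cap\Theta^{\sing}$ of codimension one in $T$ such that $\rk Q_w\le r+2$ for every $w\in P$, where $r$ is the generic rank of $q$ on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation~\eqref{eq:c} gives $c(z+\lambda)=c(z)+\pi H(v,\lambda)$. Under the hypothesis of (i), $c(z)-\pi H(v,z)$ is therefore a pluriharmonic function on a resolution of $T$, so it is constant. Its antiholomorphic differential $-\pi H(v,dz)$ then vanishes on $T$, and hence on $B$.

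If $v$ is generic, the conclusion of (i) fails, because the orthogonal complement of $T_0B$ is tangent to an abelian subvariety. So $c$ has a pole along a prime divisor of the normalization. Let $P$ be its image. For $w\in P$, choose points $x_n\to w$ of $T\cap\Theta^{\sm}$ such that $c(x_n)\to\infty$ and the hyperplanes $T_{x_n}\Theta$ converge. By Equation~\eqref{eq:q}, the forms $-q/c$ converge to the restriction of $Q_w$ to a hyperplane. This restriction has rank at most $r$, which proves (ii).
\end{proof}

\begin{remark}\label{rem:constant}
Suppose that $\G$ is constant on a complete irreducible subvariety of positive dimension that meets $\Theta^{\sm}$. On this subvariety, $d\theta$ is a fixed covector times a section of the ample bundle $\OO(\Theta)$. Hence the subvariety meets $\Theta^{\sing}$ in codimension one.
\end{remark}

\begin{lemma}\label{lem:reduced}
If $\dim\Theta^{\sing}\le g-4$, then no Gauss divisor has a multiple component.
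\end{lemma}

\begin{proof}
Let $T$ be a multiple component of $\Gamma_v$. It meets $\Theta^{\sing}$ in codimension at least two, so Lemma~\ref{lem:pole}(i) gives $T\subset x+B$ with $H(v,T_0B)=0$. If $\dim B=g-2$, then $\G$ has the constant value $T_0B+\mathbb Cv$ on $T$, contradicting Remark~\ref{rem:constant}.

So $\dim B=g-1$, and we can write $\Theta|_{x+B}=T+T'$. Suppose that $T'\ne0$. An ample divisor on $B$ is connected, so $T\cap T'$ has dimension at least $g-3$. On this intersection $d\theta$ annihilates $T_0B$ and $v$, and therefore vanishes. This is again a contradiction.

Thus $T$ is a fiber of the projection $p\colon\Theta\to A/B$. Write $\Gamma_v=2T+M$, and let $E$ be the elliptic curve complementary to $B$. For $0\ne e\in E$, the class of $(\Theta+e)-\Theta$ comes from $\Pic^0(A/B)$. Hence $(\Theta+e)|_\Theta$ is linearly equivalent to $T+T_e+M$ for some fiber $T_e$ of $p$. Since $h^0(\Theta,\OO(\Theta+e))=1$, we get $T\subset\Theta+e$. It follows that $\Theta=T+E$, contradicting ampleness.
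\end{proof}

\subsection{A curve of non-normal Gauss divisors}

In this subsection we assume that $g\ge5$, that $\dim\Theta^{\sing}\le g-4$, and that $\Gamma_v$ is non-normal for general $[v]$ in an irreducible nondegenerate curve $F$.

\begin{notation}\label{not:T}
Each $\Gamma_v$ is a local complete intersection, so it is singular in codimension one. Hence the locus $\{([v],x):x\in\Gamma_v^{\sing}\}\subset F\times\Theta$ has a component $\mathcal R$ dominating $F$ with fibers of dimension at least $g-3$.

We fix a very general value of the local parameter $t$, write $v,v',v''$ for $v(t)$ and its derivatives, and let $T$ be a component of the fiber of $\mathcal R$. Lemma~\ref{lem:pole}(ii) shows that $\dim T=g-3$ and $\dim\Theta^{\sing}=g-4$, so Proposition~\ref{prop:sing} applies. We set
\[
a:=\partial_{v''}\theta|_T,\qquad b:=\partial_v^3\theta|_T .
\]
Both are sections of $\OO_T(\Theta)$, since $\theta$, $\partial_v\theta$ and $\partial_v^2\theta$ vanish on $T$.
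\end{notation}

The kernel of $q$ contains the tangent space of $T$ at a general point, so $\rk q\le2$ everywhere on $T\cap\Theta^{\sm}$. By Lemma~\ref{lem:pole}(ii) and Proposition~\ref{prop:sing}, the open set
\[
T^\circ:=\{x\in T\cap\Theta^{\sm}:\rk q=2\}
\]
is nonempty.

Since $t$ is general, the normalization $T^\nu$ of $T$ is a component of the fiber of the normalization of $\mathcal R$, and the latter is smooth over $F$ at the smooth points of $T^\nu$. Near such a point over $\Theta^{\sm}$, a lift of $\partial/\partial t$ gives a holomorphic vector $\dot x\in T_x\Theta$. Differentiating $\partial_v\theta=0$ and using Equation~\eqref{eq:c}, we find that $\partial_{v'}\theta=0$ on $\mathcal R$. In particular $a\ne0$, by Lemma~\ref{lem:transversal} with $k=3$. Differentiating the second part of Equation~\eqref{eq:c} gives
\begin{equation}\label{eq:xdot}
q(\dot x,u)=-\partial_u\partial_{v'}\theta\qquad\text{for }u\in T_x\Theta .
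\end{equation}
The derivative of $\partial_{v'}\theta=0$ is $a+\partial_{\dot x}\partial_{v'}\theta=0$, and we also have $\partial_v\partial_{v'}\theta=c\,\partial_{v'}\theta=0$. Therefore
\begin{equation}\label{eq:gram}
q(\dot x,\dot x)=a,\qquad q(\dot x,v)=0,\qquad q(v,v)=b .
\end{equation}

The next three lemmas examine $b/a$ on $T^\circ$, along $\Theta^{\sing}$, and along the divisors where $q$ degenerates.

\begin{lemma}\label{lem:nodal}
Along $T^\circ$, the variety $T$ is smooth, $\Gamma_v$ consists of two smooth branches crossing transversally along $T$, and $b/a$ is regular. Each branch determines a local square root of $-b/a$, and the two roots are opposite.
\end{lemma}

\begin{proof}
View $\partial_{v(t)}\theta$ as a function of $t$ and of $x\in\Theta$. By the Morse lemma with parameters, it equals $\xi\eta+h(t,y)$ in suitable local coordinates $(t,\xi,\eta,y)$. The variety $\mathcal R$ lies in $\{\xi=\eta=0\}$ and has the same dimension. Hence the two coincide and $h=0$.

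Let $\xi_t$ be the derivative of $\xi$ in $t$ at fixed $x$, and let $\xi_v$ be its derivative along $v\in T_x\Theta$. We use the same notation for $\eta$. Since $d\xi(\dot x)=-\xi_t$ and $d\eta(\dot x)=-\eta_t$, Equation~\eqref{eq:gram} reads
\[
a=2\xi_t\eta_t,\qquad \xi_t\eta_v+\eta_t\xi_v=0,\qquad b=2\xi_v\eta_v .
\]
Thus $\kappa:=\xi_v/\xi_t=-\eta_v/\eta_t$ satisfies $\kappa^2=-b/a$. The function $\xi_v/\xi_t$ on $T$ does not change when $\xi$ is multiplied by a unit, so it depends only on the branch $\{\xi=0\}$.

Finally, $\kappa$ is regular except where $\xi_t=\eta_t=0$. At such a point $\xi\eta$ vanishes to order at least four in $t$, that is, $\G(x)\in\Lambda_4(t)$. By Lemma~\ref{lem:transversal}, these points have codimension at least two in $T$.
\end{proof}

\begin{lemma}\label{lem:W}
Let $W\subset T$ be a component of $\Theta^{\sing}$ of dimension $g-4$, and let $w\in W$ be general. Near $w$, the variety $T$ is smooth, $\Gamma_v$ consists of two smooth branches crossing transversally along $T$, and $b/a$ is regular.
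\end{lemma}

\begin{proof}
The form $Q_w$ has rank $4$ by Proposition~\ref{prop:sing}, since its kernel contains $T_wW$. Since $\partial_v^2\theta=0$ on $T$, we have $Q_w(v,v)=0$ along $W$. There are finitely many possible $W$ and $t$ is general, so $Q_w$ vanishes on all of $F$, as in the theorem of Andreotti and Mayer \cite{AM}. Projection from the kernel of $Q_w$ maps $F$ to a nondegenerate curve on a smooth quadric surface. A general tangent line of this curve is not contained in the surface, so
\[
Q_w(v,v'')=-Q_w(v',v')\neq0 .
\]

In particular, the hypersurface $M=\{\partial_v\theta=0\}\subset V$ is smooth at $w$, with tangent space $\ker Q_w(v,\cdot)$. The Hessian of $\theta|_M$ at $w$ has rank $2$, and its kernel contains $v$. The critical locus of $\theta|_M$ contains $T$, which has codimension two in $M$. The Morse lemma now shows that $T$ is smooth at $w$, that $v\in T_wT$, and that $\theta|_M$ is a product of two coordinates.

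Since $\partial_v^2\theta$ vanishes on $T$ and $v\in T_wT$, we have $b(w)=0$. On the other hand, $da(v)=Q_w(v,v'')\neq0$. Thus $b$ vanishes along $W$, while $a$ vanishes there to order one.
\end{proof}

\begin{lemma}\label{lem:pinch}
Let $E\subset T$ be a prime divisor that meets $\Theta^{\sm}$ but not $T^\circ$. Then $a$ does not vanish on $E$.
\end{lemma}

\begin{proof}
Suppose it does. On $E$ the form $q$ has rank at most one and $q(\dot x,\dot x)=0$, so $q(\dot x,\cdot)=0$. By Equations~\eqref{eq:c} and~\eqref{eq:xdot}, both $d\partial_v\theta$ and $d\partial_{v'}\theta$ are proportional to $d\theta$ on $E\cap\Theta^{\sm}$. By continuity, every $w\in E\cap\Theta^{\sing}$ satisfies
\begin{equation}\label{eq:bad}
Q_w(v,v)=0,\qquad Q_w(v,\cdot)\wedge Q_w(v',\cdot)=0 .
\end{equation}

Since $\dim E=g-4\ge1$, we can apply Lemma~\ref{lem:pole}(ii) to $E$. It shows that $E$ contains a subvariety of $\Sigma$ of dimension $g-5$. By Proposition~\ref{prop:sing} there are finitely many such subvarieties. On each of them we may fix, independently of $t$, a point $w$ with $Q_w\neq0$. As $t$ is general, Equation~\eqref{eq:bad} holds identically in $t$ for one of these points. The second condition says that the direction of $Q_w(v(t),\cdot)$ is constant. Since $F$ is nondegenerate, $Q_w$ has rank one. The first condition then places $F$ in a hyperplane, a contradiction.
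\end{proof}

\begin{proposition}\label{prop:constant}
The function $b/a$ is a nonzero constant. Outside a subset of codimension two in $T$, the variety $T$ is smooth and $\Gamma_v$ has two smooth branches crossing transversally along it. Monodromy along $T$ does not exchange the branches.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:nodal}, \ref{lem:W} and~\ref{lem:pinch}, the function $b/a$ has no pole on $T^\nu$. Hence it is constant.

Suppose that $b=0$. At a general point, $q$ is nondegenerate on the plane $T_x\Theta/T_xT$. By Equation~\eqref{eq:gram}, the image of $v$ in this plane is isotropic and orthogonal to a non-isotropic vector, so it is zero. Then $v$ is everywhere tangent to $T$, and $T$ is invariant under the Zariski dense subgroup $\exp(\mathbb Cv)$. This is absurd.

Along a divisor $E$ as in Lemma~\ref{lem:pinch}, both $a$ and $b$ would now be generically nonzero, and Equation~\eqref{eq:gram} would give $\rk q=2$. So no such divisor exists, and the second assertion follows from Lemmas~\ref{lem:nodal} and~\ref{lem:W}. Over $T^\circ$ the branches are labeled by the two square roots of the nonzero constant $-b/a$. This proves the third assertion.
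\end{proof}

\begin{remark}
Let $C$ be a nonhyperelliptic curve, and let $v(t)$ be the derivative of its Abel map. The two branches are translates of $W_{g-2}(C)$ and $-W_{g-2}(C)$, moving with velocities $v$ and $-v$. In this case $\kappa=\pm1$.
\end{remark}

\begin{proposition}\label{prop:reducible}
The divisor $\Gamma_v$ is reducible.
\end{proposition}

\begin{proof}
Suppose not. Cutting with $g-4$ general very ample divisors of $A$, we obtain an irreducible surface $S\subset\Gamma_v$. By Proposition~\ref{prop:constant}, $S\cap T$ is a smooth curve along which $S$ has normal crossings. Let $S'\to S$ be the normalization along this curve. The same proposition shows that the preimage of $S\cap T$ consists of two disjoint copies of it.

Gluing copies of $S'$ in a chain gives a connected infinite cyclic cover of $S$ that is trivial over $S'$. Hence $H^1(S,\mathbb Q)\to H^1(S',\mathbb Q)$ is not injective. However, $S$ is obtained from $A$ by successive ample Cartier divisors. The Lefschetz theorem for local complete intersections \cite[II.1.2]{GM} gives $H^1(S,\mathbb Q)=H^1(A,\mathbb Q)$. This group is pure of weight one, so it injects into the cohomology of a resolution of $S$ \cite[Proposition~8.2.5]{Del}. The resolution factors through $S'$, and we have a contradiction.
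\end{proof}

\begin{theorem}\label{thm:nonnormal}
An indecomposable ppav of dimension $g\ge5$ is a Jacobian if and only if there is an irreducible nondegenerate curve $F\subset\Proj$ such that $\Gamma_v$ is non-normal for general $[v]\in F$.
\end{theorem}

\begin{proof}
On a Jacobian, the Gauss divisor of a general point of the canonical curve is connected and reducible, hence non-normal.

Conversely, let $F$ be given. If $\dim\Theta^{\sing}=g-3$, we apply Theorem~\ref{thm:known}(i). Otherwise, Proposition~\ref{prop:reducible} shows that $\Gamma_v$ is reducible for very general $[v]\in F$. Reducibility is a constructible condition, so Theorem~\ref{thm:known}(v) applies.
\end{proof}

\section{A Schottky theorem via the branch locus}

\subsection{Divisors contracted by the Gauss map}

To apply Theorem~\ref{thm:nonnormal}, we need a ramification divisor on $\Theta$ itself that dominates a component of the branch locus. This is automatic when $A$ is simple, since the fibers of $\G$ are then finite. The next lemma treats the general case.

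\begin{lemma}\label{lem:contracted}
Assume that $\dim\Theta^{\sing}\le g-4$ and that $F=\Br(\Theta)^\vee$ is an irreducible curve. Then $\G$ contracts no divisor of $\Theta$.
\end{lemma}

\begin{proof}
Let $D$ be a contracted prime divisor. We first describe its fibers. By countability, there is an abelian subvariety $B$ such that each point of a Zariski dense subset of $D$ lies on a positive-dimensional component of a fiber of $\G|_D$ that generates $B$. Then $\G(D)\subset\Pi_B$.

Let $p\colon A\to A/B$ be the projection. For general $x\in D$, the covector $\G(x)$ is conormal to $p(D)$ at $p(x)$. Hence $p(D)$ has codimension one or two. The fibers of $p|_D$ have positive dimension. By Remark~\ref{rem:constant} and the bound on $\dim\Theta^{\sing}$, the map $\G$ is not constant on a general one. It follows that $p(D)$ has codimension two and that $D=p^{-1}(p(D))$.

Let $z_1,z_2$ be local equations for $p(D)$, and write $\theta=z_1s_1+z_2s_2$. On a general coset of $B$ in $D$, the map $\G$ is the pencil of ample divisors $[s_1:s_2]$. This pencil has no fixed component, since its base locus lies in $\Theta^{\sing}$. By the choice of $B$, the components $\Phi$ of its general member are components of fibers of $\G|_D$. Thus $\dim B\ge2$, and a dimension count shows that $\G(D)$ is dense in $\Pi_B$. The pencil has base points, so its Stein factorization has a rational base. Therefore the divisors $\Phi$ in a fixed coset are ample and linearly equivalent.

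Next, blow up $\Proj^\vee$ along $\Pi_B$. The exceptional divisor is $\mathcal E=\Pi_B\times\Proj(T_0B)^\vee$. Near a general point of $D$ we have $(z_1,z_2)=\epsilon(s_2,-s_1)$ on $\Theta$, where $\epsilon$ is a local equation of $D$. The restriction of $d\theta$ to $T_0B$ is then $\epsilon(s_2\,ds_1-s_1\,ds_2)$. So the lift of $\G$ maps $D$ dominantly to $\mathcal E$, and its restriction to $\Phi$ is the Gauss map $\G_\Phi$ of $\Phi$ in its coset.

By Lemma~\ref{lem:span}, the set $F\cap\Proj(T_0B)$ is finite. Let $\mathcal A\subset\Proj(T_0B)^\vee$ be the dual arrangement of hyperplanes. We claim that, for general $[\omega]\in\Pi_B$, the strict transform of $\Br(\Theta)$ meets $\{[\omega]\}\times\Proj(T_0B)^\vee$ inside $\mathcal A$. Indeed, let $\eta\in V^\vee$ vanish at no point of $F\cap\Proj(T_0B)$. Consider the hyperplane $\omega'+\epsilon\eta'$, where $(\omega',\eta')$ is near $(\omega,\eta)$, $[\omega']\in\Pi_B$, and $\epsilon\neq0$ is small. On the normalization of $F$, near a base point of $\Pi_B$, it is defined by $s^m+\epsilon=0$ in a suitable local coordinate $s$. Elsewhere Bertini's theorem applies. So this hyperplane is transversal to $F$ and avoids the finitely many points of $F$ dual to hyperplanes in $\Br(\Theta)$. This proves the claim.

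The normalization of the blow-up in the function field of $\Theta$ is \'etale away from $\mathcal E$ and the strict transform of $\Br(\Theta)$. By the claim and Abhyankar's lemma, $\G_\Phi$ is birationally an \'etale cover of the complement of $\mathcal A$, of degree at most $\deg\G$. There are finitely many such covers. Hence uncountably many $\Phi$ in one coset have the same smooth projective model. Up to translation, this model has countably many maps to $B$. We conclude that an ample divisor on $B$ has uncountably many linearly equivalent translates, which is impossible.
\end{proof}

\subsection{Proof of the main result}

\begin{theorem}\label{thm:main}
An indecomposable ppav $(A,\Theta)$ of dimension $g\ge4$ is the Jacobian of a smooth curve if and only if $\Br(\Theta)^\vee$ is an irreducible curve.
\end{theorem}

\begin{proof}
For a Jacobian, $\Br(\Theta)^\vee$ is the image of the canonical map, by \cite{And} and \cite[Theorem~B]{APP}.

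Conversely, assume that $F=\Br(\Theta)^\vee$ is an irreducible curve. It is nondegenerate by Lemma~\ref{lem:span}, and $\Br(\Theta)$ is the union of $F^\vee$ and finitely many hyperplanes. By Theorem~\ref{thm:known}(i), we may assume that $\dim\Theta^{\sing}\le g-4$.

The Jacobian determinant of $\G$ extends to a section of the ample bundle $\OO_\Theta((g+1)\Theta)$. It therefore vanishes along a prime divisor $R\subset\Theta$. By Lemma~\ref{lem:contracted}, $R$ dominates a component of $\Br(\Theta)$. If this component were the hyperplane dual to $[v]$, then $R$ would be a multiple component of $\Gamma_v$, contradicting Lemma~\ref{lem:reduced}. So $R$ dominates $F^\vee$.

At a general point of $R$, the image of $d\G$ is the tangent space of $F^\vee$. Hence, for general $t$, the divisor $\Gamma_{v(t)}=\G^*\Lambda_1(t)$ is singular along a $(g-3)$-dimensional component of $R\cap\G^{-1}(\Lambda_2(t))$. If $g\ge5$, Theorem~\ref{thm:nonnormal} concludes the proof.

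Let $g=4$, and suppose that $(A,\Theta)$ is not a Jacobian. By Lemma~\ref{lem:pole}(ii), $\Theta$ is singular. By Theorem~\ref{thm:known}(iv), it has an ordinary double point $w$ with $w=-w$. Near $w$, the Gauss graph is the blow-up of $\Theta$ at $w$, and the exceptional quadric maps isomorphically onto its dual. The involution $-1$ fixes the exceptional quadric pointwise, and $\G\circ(-1)=\G$. So the dual quadric is a component of $\Br(\Theta)$. Then $\Br(\Theta)^\vee$ contains a surface, a contradiction.
\end{proof}

\section{Other polarizations and Prym varieties}

In this final section we prove Theorem~C. We let $X\subset A$ be an ample prime divisor such that $F=\Br(X)^\vee$ is a smooth irreducible curve, cut out scheme-theoretically by quadrics. We show that these quadrics give differential equations for the inverse of the Gauss map. As in the classical theory of translation manifolds, their solutions involve abelian integrals.

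\subsection{The support function}

Let $x(\omega)\in V$ be a lift of a local inverse of $\G$, viewed as a function of $\omega\in V^\vee$. Set $S(\omega):=\omega(x(\omega))$. This function is homogeneous of degree one. Since $\omega(dx)=0$, its gradient is $x$. For a quadric $Q$ on $V$, we let $Q(\partial)S$ be the pairing of $Q$ with the Hessian of $S$.

\begin{lemma}\label{lem:wave}
If $Q$ vanishes on $F$, then $Q(\partial)S=0$.
\end{lemma}

\begin{proof}
The function $Q(\partial)S$ does not depend on the lift. It defines a meromorphic section of $\OO_Y(-1)$, with $Y$ as in Section~\ref{sub:gauss}. This section is regular away from $\Br(X)$, because a rational map from a smooth variety to $A$ is a morphism.

Near a general point, $\Br(X)$ has an equation $h$, homogeneous of degree one, whose gradient lies in the cone over $F$. For a hyperplane we take a linear form. For $F^\vee$ we take the critical value of $t\mapsto\omega(v(t))$, whose gradient is $v(t)$ at the critical point $t=t(\omega)$. Since the gradient of $S$ is bounded, its Puiseux expansion has the form
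\begin{equation}\label{eq:puiseux}
S=S_0+\sum_{j=1}^{e-1}u_j\,h^{1+j/e},
\end{equation}
with $S_0$ and $u_j$ holomorphic. As $Q(\nabla h,\nabla h)=0$, the function $Q(\partial)S$ is bounded. So it is a global section of $\OO_Y(-1)$, and it vanishes.
\end{proof}

\begin{lemma}\label{lem:integral}
Let $\omega$ be close to a general point of $F^\vee$. Let $t_1,t_2$ be the two colliding points of $F\cap\omega$, and let $\sigma$ be the local monodromy. For each branch $x$ there is a holomorphic germ $\psi$ from $F$ to $V$, with $\psi'(t)\in\mathbb Cv(t)$, such that
\[
\sigma x-x=\psi(t_1)-\psi(t_2).
\]
\end{lemma}

\begin{proof}
Consider a function $uh^\alpha$ with $\alpha\notin\mathbb Z$, where $u$ is holomorphic and does not vanish on $F^\vee$. Assume that it is homogeneous of degree one and is annihilated by $Q(\partial)$ for all quadrics $Q$ containing $F$. The Hessian of $h$ is $-v'\otimes v'/\omega(v'')$, and $Q(v',v')=-Q(v,v'')$. Setting $\xi:=Q(v,\cdot)$, the vanishing of the coefficient of $h^{\alpha-1}$ gives
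\[
2\,\partial_\xi u+u\,\frac{\xi(v'')}{\omega(v'')}=0\qquad\text{on the cone over }\Lambda_2(t).
\]
The covectors $\xi$ span this cone, because the quadrics cut out $F$. Hence $u=\rho(t)\,\omega(v'')^{-1/2}$ on $\{h=0\}$, for some function $\rho$. Homogeneity then forces $\alpha=3/2$.

Now consider $I(\omega):=\int_{t_1}^{t_2}\omega(v(t))\rho(t)\,dt$. It is $h^{3/2}$ times a holomorphic function, which restricts on $\{h=0\}$ to a fixed nonzero multiple of $\rho\,\omega(v'')^{-1/2}$. Its gradient is $\int_{t_1}^{t_2}v\rho\,dt$. Its Hessian is a combination of the tensors $v(t_i)\otimes v(t_i)$, so $Q(\partial)I=0$. Applying the previous paragraph to the difference, we see that $uh^\alpha$ is a constant multiple of $I$.

By Lemma~\ref{lem:wave}, this applies to each nonzero term of the sum in Equation~\eqref{eq:puiseux}. Therefore $\sigma S-S$ is an integral of the above form. Taking gradients proves the lemma.
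\end{proof}

\subsection{Classification}

We now use the monodromy action on the group generated by the branches of $x$. This group also plays a central role in Kr\"amer's work on Gauss maps \cite{Kra}.

\begin{theorem}\label{thm:prym}
Assume in addition that $g\ge4$, that $F$ has genus $p\ge2$, and that $A$ is the Albanese variety of a resolution of $X$. Then an isogeny maps $X$ onto a translate of one of the divisors (i) and (ii) of Theorem~C. The curve $F$ is embedded by $|\omega_F|$ in the first case, and by the moving part of $|\omega_F\otimes\eta|$ in the second.
\end{theorem}

\begin{proof}
Since $F^\vee\subset\Br(X)$, there is a branch $x$ for which the germ $\psi$ of Lemma~\ref{lem:integral} is not constant. Fixing $t_2$, we see that $\psi$ is algebraic as a map to $A$. So it extends to a morphism from a finite Galois cover of $F$ to $A$. Its branches, taken modulo constants, span a $\mathbb Q$-local system $N_0$ with finite monodromy on a dense open subset of $F$.

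For such a local system $N$, let $R(N)$ be the local system on a dense open subset of $\Proj^\vee$ with fiber $\bigoplus_{t\in F\cap\omega}N_t$. Let $M$ be the $\mathbb Q$-span, modulo constants, of the branches of $x$ and of the $\psi(t)$ for $t\in F\cap\omega$. Summation defines a map $R(N_0)\to M$ whose image contains $\sigma x-x\ne0$. The monodromy is finite, so there is an equivariant map $M\to R(N_0)$ that is a section over this image. Let $n=(n_t)$ be the image of $x$. Then $n$ is single-valued on $X$, and $\sigma n\neq n$. After projecting to a summand, we may assume that $n\in R(N)$ with $N\subset N_0$ irreducible. The condition $\sigma n\ne n$ says that $w:=n_{t_1}-n_{t_2}$ is nonzero.

Let $C\to F$ be the Galois cover defined by the monodromy of $N$, with group $G$. Set $r:=\rk N$. For $y\in F$, let $m_y$ be the order of the local monodromy, and let $d_y$ be the codimension of its space of invariants. Since $N$ is defined over $\mathbb Q$, we have $1-1/m_y\le d_y/2$.

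For $\beta\in(H^0(C,\omega_C)\otimes N^\vee)^G$, the sum $\sum_t\langle\beta(t),n_t\rangle$ is a holomorphic $1$-form on a resolution of $X$. Suppose it vanishes. Applying $\sigma-1$, and using that $t_1$ and $t_2$ vary independently, we get $\langle\beta,w\rangle=0$. Irreducibility of $N$ then gives $\beta=0$. By the Chevalley--Weil formula, we obtain
\begin{equation}\label{eq:lower}
r(p-1)+\tfrac12\sum_y d_y+\dim N^G\le g .
\end{equation}
On the other hand, the differential of a nonzero element of $N$ is a nonzero section of $\omega_C\otimes\OO_F(-1)$ on $C$. By the Hurwitz formula,
\begin{equation}\label{eq:upper}
\deg F\le2p-2+\sum_y(1-1/m_y)\le2p-2+\tfrac12\sum_yd_y .
\end{equation}
Lemma~\ref{lem:span} gives $g\le h^0(\OO_F(1))$. Thus $g\le p-1+\frac12\sum d_y$ if $\OO_F(1)$ is nonspecial, and $4\le g\le p$ if it is special. In both cases Equation~\eqref{eq:lower} forces $r=1$.

Assume first that $N$ is trivial. Then $p\le g$ and $\deg F\le2p-2$, so $F$ is a canonical curve of genus $g$. Let $D_x$ be the sum of the points $t\in F\cap\G(x)$ with $n_t=n_{t_1}$. Since $\sigma$ changes $D_x$ by $t_2-t_1$, the rational map $x\mapsto\OO_F(D_x)$ induces an isogeny $A\to J(F)$. The image of $X$ is a divisor. Both $D_x$ and its residual are effective, so $\deg D_x=g-1$, and we are in case (i).

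Assume now that $N$ is the sign representation of a double cover $C\to F$, with involution $\iota$ and line bundle $\eta$. The differential of a generator of $N$ is a nonzero section of $\omega_F\otimes\eta\otimes\OO_F(-1)$. Together with Equation~\eqref{eq:lower}, this identifies $V^\vee$ with $H^0(F,\omega_F\otimes\eta)$. In particular the Prym variety has dimension $g$.

Let $I\subset F\cap\G(x)$ be the set where $|n_t|$ is maximal. Over each $t\in I$, there is exactly one point of $C$ at which $n_t$ is a positive multiple of the generator. Let $D_x$ be the sum of these points. The monodromy of a general hyperplane section of $F$ is the full symmetric group. So, if $I$ were a proper subset, a conjugate of $\sigma$ would exchange a point of $I$ with a point outside $I$. It would change $D_x$ by $y_2-y_1$, where $y_1,y_2\in C$ vary independently. Then $A$ would surject onto $J(C)$, which has dimension $g+p$. Hence $\Nm D_x=F\cap\G(x)$.

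Since $\sigma n\neq n$, the monodromy $\sigma$ now changes $D_x$ by $(y_2-\iota y_2)-(y_1-\iota y_1)$. These classes generate the Prym variety. So $x\mapsto\OO_C(D_x)$ induces an isogeny from $A$ onto it, and we are in case (ii).
\end{proof}

\begin{remark}
In case (ii), the tangent space at a general $\OO_C(D)$ is spanned by the images of the points of $D$ under $|\omega_F\otimes\eta|$. The Gauss map is therefore $D\mapsto\Nm D$. Thus the Prym-canonical curve examined in \cite{SV} governs the Gauss map of this divisor, while by Theorem~A it is never the dual of the branch locus of a non-Jacobian Prym theta divisor of dimension at least three. Gauss maps of divisors on Prym varieties of ramified covers were studied by Marcucci and Pirola \cite[Section~4.1]{MaP}.
\end{remark}

\end{document}
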